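\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmi}{Theorem I}
\newtheorem*{thmii}{Theorem II}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Sp}{{\mathbb S}^3}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title[Thin free boundaries in dimension four]{Lower dimensional free boundaries of small order have no singular points in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider minimizers, of arbitrary sign, of
\[
\int_D |x_{N+1}|^{1-2s}|\nabla U|^2+\int_{D\cap(\R^N\times\{0\})}\lambda^+\chi_{\{U>0\}}+\lambda^-\chi_{\{U<0\}}\ d\H^N .
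\]
We prove that if $s>0$ is small and $N\le 4$, then the free boundaries have no singular points. In higher dimensions the singular set has dimension at most $N-5$. The main step is to show that, for small $s$, minimizing cones of the fractional one-phase problem in $\R^4$ are flat.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<s<1$, $a=1-2s$ and $\lambda^\pm>0$. For an open set $D\subset\R^{N+1}$ let $D'=D\cap(\R^N\times\{0\})$. We are concerned with minimizers of
\begin{equation}\label{E: functional}
J(U)=\int_D|x_{N+1}|^a|\nabla U|^2+\int_{D'}\lambda^+\chi_{\{U>0\}}+\lambda^-\chi_{\{U<0\}}\ d\H^N
\end{equation}
and with their free boundaries $\Gamma^\pm=D'\cap\partial\{\pm U(\cdot,0)>0\}$. By the extension theorem of \cite{CS}, this is a local form of the two-phase Bernoulli problem for $(-\Delta)^s$ in $\R^N$.

Allen \cite{A} proved that $\Gamma^+$ and $\Gamma^-$ never meet, extending the case $s=1/2$ treated in \cite{AP}. Near each free boundary point one is therefore left with the one-phase problem of Caffarelli, Roquejoffre and Sire \cite{CRS}. There the free boundary is $C^{1,\gamma}$ near every point with a flat blow-up \cite{DSS,EKPSS}. What remains is to find the critical dimension $k_s^*$, the least $N$ for which a non-flat minimizing cone exists.

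\subsection*{Motivation and Earlier Work}
For the classical one-phase problem, minimizing cones are flat in dimension three by Caffarelli, Jerison and Kenig \cite{CJK}, in dimension four by Jerison and Savin \cite{JS}, and in dimensions five and six by the recent preprint \cite{O}. A singular minimizer exists in dimension seven \cite{DJ}. The proofs in \cite{CJK,JS} use the Hessian of the solution. In the fractional problem the Hessian is too singular at the free boundary to serve as a test function.

The published bound for $0<s<1$ is $k_s^*\ge3$. It is due to De Silva and Savin \cite{DS} for $s=1/2$, and to Engelstein, Kauranen, Prats, Sakellaris and Sire \cite{EKPSS} in general. Fern\'andez-Real and Ros-Oton \cite{FR} computed the second variation and excluded non-flat axially symmetric stable cones for $N\le5$. They conjectured that all stable cones are flat for $N\le6$.

There is a parallel question for nonlocal minimal surfaces. For order close to $1$ we refer to \cite{CCS,DSTV}. For order close to $0$, Lawson cones were studied in \cite{DDW}, and Tsiamis \cite{T} showed that stable cones in $\R^3$ are flat. Our argument, like that of \cite{T}, passes to the limit of vanishing order.

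\subsection*{Main Results}
We reach the dimension of the Jerison--Savin theorem, without any symmetry assumption, when $s$ is small.

\begin{thmi}
There is $s_0>0$ with the following property. Let $0<s<s_0$ and let $U$ be a minimizer of \eqref{E: functional}. If $N\le4$, then $\Gamma^+$ and $\Gamma^-$ are disjoint, and each is locally a $C^{1,\gamma}$ hypersurface of $D'$. If $N\ge5$, the same holds outside a relatively closed set of locally finite $\H^{N-5}$ measure.
\end{thmi}

This is a consequence of the following classification.

\begin{thmii}
There is $s_0>0$ such that, for $0<s<s_0$ and $N\le4$, every minimizing cone over $\R^N$ is flat. That is, $k_s^*\ge5$.
\end{thmii}

These results settle only part of the conjecture in \cite{FR}. They concern minimizers, the number $s_0$ comes from a compactness argument, and we do not reach $s=1/2$ or $N=5,6$.

The proof uses only first derivatives of the trace $u$ of the cone. We test stability with two functions and compare what they say about the average of $\nabla u$ over the unit sphere. The function $(\partial_eu)^-$ shows that this average is small unless $u$ is flat. The function $|\nabla u|$ shows that it is never small. In the limit $s\to0$ both bounds are explicit, and they are incompatible.

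Several ingredients are borrowed. The test function $|\nabla u|$ goes back to Sternberg and Zumbrun \cite{SZ}; see \cite{CF} for the fractional Laplacian. That nonlocal stability controls the $BV$ norm was discovered by Cinti, Serra and Valdinoci \cite{CSV}. The critical radial weight is the one used in \cite{CJK,FR}. In Section \ref{S: harmonics} we replace a kernel by a positive definite minorant, as in the linear programming bounds of Yudin \cite{Y}, and we bound perimeter from below by duality, in the spirit of Ledoux \cite{L}.

\subsection*{Outline of Paper}
\begin{itemize}
\item Section \ref{S: cones} collects known results and passes to the nonlocal formulation.
\item Section \ref{S: stability} states the two stability inequalities and reduces them to the sphere.
\item Section \ref{S: limit} takes the limit $s\to0$.
\item Sections \ref{S: moment} and \ref{S: harmonics} bound the first moment of the limit from above and from below.
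\item Section \ref{S: proof} proves Theorems I and II. The stability inequalities are proved in the appendix.
\end{itemize}

\subsection*{Notation and Terminology}
A \emph{minimizing cone over $\R^N$} is a function $U\ge0$ on $\R^{N+1}$, not identically zero, even in $x_{N+1}$ and homogeneous of degree $s$, which minimizes $J$ with $\lambda^+=1$ in every ball. We write $u=U(\cdot,0)$ and call the cone \emph{flat} if $u$ is a multiple of $(x\cdot e)_+^s$.

We set $V=\nabla u$, $V_e=e\cdot V$ and $V_e^\pm=\max\{\pm V_e,0\}$. In double integrals over $x$ and $y$, we write $f$ for $f(x)$ and $\tilde f$ for $f(y)$. We put
\[
\Theta=|V||\tilde V|-V\cdot\tilde V\ge0 .
\]
The symbol $\E$ denotes the average over $\Sp\subset\R^4$ in all variables, and $\E_y$ the average in $y$ only. For $x,y\in\Sp$ we write $c=x\cdot y=\cos\theta$ and $S=\sin\theta$. For a kernel $g=g(c)$ we put $g*f(x)=\E_y[g(x\cdot y)f(y)]$, and we say that $g\in W^{1,1}$ if $y\mapsto g(x\cdot y)$ lies in $W^{1,1}(\Sp)$.

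\section{Minimizing Cones}\label{S: cones}

We use two known theorems.

\begin{theorem}[{\cite[Theorem I]{A}}]\label{T: allen}
If $U$ minimizes \eqref{E: functional}, then $\Gamma^+\cap\Gamma^-=\emptyset$. Every point of $\Gamma^\pm$ is the center of a solid ball in which $\pm U\ge0$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{EKPSS}}]\label{T: ekpss}
The free boundary of a nonnegative even minimizer is locally a $C^{1,\gamma}$ hypersurface outside a relatively closed set $\Sigma$. If $N<k_s^*$, then $\Sigma$ is empty. Otherwise $\Sigma$ has locally finite $\H^{N-k_s^*}$ measure.
\end{theorem}

From now until Section \ref{S: proof} we take $N=4$. Let $K(z)=|z|^{-4-2s}$ and
\[
\cL f(x)=\mathrm{p.v.}\!\int K(x-y)(f-\tilde f)\,dy,\qquad
\cE(f,g)=\frac12\iint K(x-y)(f-\tilde f)(g-\tilde g).
\]
The next lemma is standard; compare \cite[Appendix A]{EKPSS}.

\begin{lemma}\label{L: nonlocal}
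The trace $u$ of a minimizing cone is continuous, lies in $H^s_{loc}$ and is not identically zero. There is $\Lambda>0$ such that
\begin{equation}\label{E: I}
I(\varphi):=2\cE(u,\varphi)+\cE(\varphi,\varphi)+\Lambda\int\big(\chi_{\{u+\varphi>0\}}-\chi_{\{u>0\}}\big)\ge0
\end{equation}
for all compactly supported $\varphi\in H^s(\R^4)$. In particular $u$ is smooth and $\cL u=0$ in $\{u>0\}$.
\end{lemma}

\begin{proof}
Continuity is proved in \cite{CRS,A}. In the upper half space, subtract from $U$ the Poisson extension of $u$, and reflect the difference oddly. The result solves $\operatorname{div}(|x_5|^a\nabla\,\cdot)=0$ in $\R^5$ and is homogeneous of degree $s<\min\{1,1-a\}$. It therefore vanishes by \cite[Section 5]{A}. So $U$ is the extension of $u$.

Let $\Phi$ be the even extension of $\varphi$ and let $\zeta_R$ be a standard cutoff at scale $R$. Since $\Phi(X)=O(|X|^{-4})$, we have $\zeta_R\Phi\to\Phi$ in energy. Compare $U$ with $(U+\zeta_R\Phi)^+$ and let $R\to\infty$. By \cite{CS}, the change in the Dirichlet integral is at most a fixed multiple of $2\cE(u,\varphi)+\cE(\varphi,\varphi)$ in the limit.
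\end{proof}

\section{Two Stability Inequalities}\label{S: stability}

The following theorem needs no regularity of the free boundary. Its proof is in the appendix.

\begin{theorem}\label{T: stability}
Let $0<s<1$ and let $u$ be the trace of a minimizing cone. Then $u\in W^{1,1}_{loc}(\R^4)$. For $0\le\eta\in C_c^\infty(\R^4)$ and $e\in\R^4$, the integral $\iint K(\eta-\tilde\eta)^2|V||\tilde V|$ is finite, and
\begin{align}
\iint K\,\eta\tilde\eta\,\Theta&\le\frac12\iint K(\eta-\tilde\eta)^2\,V\cdot\tilde V,\label{E: S1}\\
\iint K\,\eta^2\,V_e^-\tilde V_e^+&\le\frac12\iint K(\eta-\tilde\eta)^2\,V_e^-\tilde V_e^-.\label{E: S2}
\end{align}
\end{theorem}

On $\Sp$ we have $V=\nabla_{\Sp}u+su\,x$. For $s\ge0$ define
\[
\kappa_s(t,c)=(2\cosh t-2c)^{-2-s},\qquad k_s=\int_\R\kappa_s\,dt,\qquad h_s=\int_\R(\cosh t-1)\kappa_s\,dt .
\]
The kernels $k_s$ and $h_s$ are positive, increasing and convex in $c$.

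\begin{corollary}\label{C: sphere}
We have $\E[h_s|V||\tilde V|]<\infty$ and
\begin{gather}
\E[k_s\Theta]\le\E[V\cdot h_s*V],\label{E: s1}\\
\E\big[V_e^-\,(k_s*V_e^++h_s*V_e)\big]\le0 .\label{E: s2}
\end{gather}
\end{corollary}

\begin{proof}
Take $\eta=|x|^{-1}\xi(L^{-1}\log|x|)$ with $0\le\xi\in C_c^\infty(\R)$ and $\int\xi^2=1$. Let $\varrho_L(t)=\int\xi(\tau)\xi(\tau+t/L)\,d\tau$. Then $\varrho_L\to1$ as $L\to\infty$, and $0\le1-\varrho_L\le C(\cosh t-1)$ for $L\ge1$.

Pass to polar coordinates with $t=\log(|x|/|y|)$. The kernel is $K=(|x||y|)^{-2-s}\kappa_s$, and $V$ is homogeneous of degree $s-1$. After integrating in both radii and dividing by $L$, the weights $K\eta\tilde\eta$, $K\eta^2$ and $\frac12K(\eta-\tilde\eta)^2$ become
\[
\int\varrho_L\kappa_s\,dt,\qquad k_s+h_s,\qquad\int(\cosh t-\varrho_L)\kappa_s\,dt .
\]
The last one is comparable to $h_s$. Let $L\to\infty$, using Fatou's lemma on the left and dominated convergence on the right.
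\end{proof}

Assume from now on that $s\le1/4$. Then $h_s\le C\theta^{-3/2}$ and $|\partial_\theta h_s|\le C\theta^{-5/2}$. Hence $h_s\in W^{1,1}$, and $h_s\to h_0$ in $W^{1,1}$ as $s\to0$. For any $g\in W^{1,1}$, integration by parts gives
\begin{equation}\label{E: parts}
g*V_e(x)=-\E_y\Big[u(y)\Big(g'(c)\,(e\cdot x-c\,e\cdot y)-(3+s)\,g(c)\,e\cdot y\Big)\Big].
\end{equation}
This holds for almost every $x$. The right side is continuous, and we use it as the definition at every $x$. In particular
\begin{equation}\label{E: bounded}
|h_s*V|\le C\max_{\Sp}u .
\end{equation}

\begin{lemma}\label{L: point}
If $u$ is not flat and $e\cdot\E V>0$, then $k_s*V_e^++h_s*V_e\le0$ on a subset of $\Sp$ of positive measure.
\end{lemma}

\begin{proof}
By \eqref{E: s2} the conclusion holds whenever $V_e^-\not\equiv0$. Let $H=\{e: e\cdot\E V>0\}$ and $M=\{e\in H: V_e\ge0\}$. We must show that $M$ is empty.

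The set $M$ is closed in $H$. If $e_0\in M$, then \eqref{E: bounded} gives
\[
k_s*V_e^++h_s*V_e\ge k_s(-1)\,e\cdot\E V-C|e-e_0|\max_{\Sp} u .
\]
This is positive for $e$ near $e_0$, so such $e$ belong to $M$. Thus $M$ is also open.

If $M$ were nonempty, it would equal $H$. Then $V_e\equiv0$ for all $e\perp\E V$, and $u$ would be a monotone function of one variable. A nonnegative homogeneous function of this kind is flat.
\end{proof}

\section{The Limit of Vanishing Order}\label{S: limit}

Write $k=k_0$, $h=h_0$ and $q=k+h$. Differentiating the formula $\int(2\cosh t-2c)^{-1}dt=(\pi-\theta)/S$ in $c$, we find
\begin{equation}\label{E: kernels}
k=\frac{S+(\pi-\theta)c}{2S^3},\qquad q=\frac{\pi-\theta+Sc}{2S^3},\qquad h=\frac{\pi-\theta-S}{2S(1+c)} .
\end{equation}
Since $\kappa_s\ge\kappa_0\,(1-s\log(2\cosh t+2))$, we also have
\begin{equation}\label{E: ks}
k_s\ge(1-Cs)\,k .
\end{equation}

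\begin{proposition}\label{P: limit}
Suppose that non-flat minimizing cones over $\R^4$ exist for a sequence $s\to0$. Then there is $w\in BV(\Sp)$ with $w=\pm1$ and $\E w=0$, whose gradient $W$ and total variation $A=\E|W|$ satisfy the following.
\begin{enumerate}
\item If $\mu_0,\mu_1\ge0$ and $\mu_0+\mu_1c\le k(c)$ on $[-1,1)$, then
\[
\mu_0\big(A^2-|\E W|^2\big)-\mu_1\big|\E[W\otimes x]\big|^2\le\E[W\cdot h*W].
\]
\item If $\E W\ne0$, $e=\E W/|\E W|$, and $Y\in W^{1,1}$ satisfies $h\le Y\le q$, then $Y*W_e(x)\le0$ at some $x\in\Sp$.
\end{enumerate}
\end{proposition}

\begin{proof}
The equation $\cL u=0$ and the results of Section \ref{S: stability} are unaffected if we multiply $u$ by a positive constant. We normalize so that $\E u=1$.

\emph{Step 1: a uniform bound.} Put
\[
m_s=\int\cosh(2t)\,\kappa_s\,dt,\qquad b_s=\E_y\int\big(\cosh2t-\cosh(2-s)t\big)\kappa_s\,dt .
\]
In polar coordinates the equation $\cL u=0$ reads
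\begin{equation}\label{E: eq}
\mathrm{p.v.}\,\E_y[m_s(u-\tilde u)]=b_s\,u(x)\qquad\text{on }\Sp\cap\{u>0\}.
\end{equation}
For $|t|\ge1$ we have $\kappa_s=e^{-(2+s)|t|}(1+O(e^{-|t|}))$, and for $|t|\le1$ we have $\kappa_s\le C(t^2+\theta^2)^{-2-s}$. Therefore
\[
1-Cs\le s\,m_s\le1+Cs\,\theta^{-3-2s},\qquad s\,b_s=\tfrac12+O(s).
\]
At a maximum point of $u$ on $\Sp$, \eqref{E: eq} gives $(1-Cs)(\max u-1)\le(\frac12+Cs)\max u$. Hence $\max u\le2+O(s)$.

\emph{Step 2: compactness.} By \eqref{E: s1} and \eqref{E: bounded},
\[
k_s(-1)\big((\E|V|)^2-|\E V|^2\big)\le C\,\E|V| .
\]
Also $|\E V|\le C$ by \eqref{E: parts}. So $\E|V|\le C$. Along a subsequence $u\to1+w$ in $L^1(\Sp)$, where $|w|\le1$ and $\E w=0$. Moreover $V\rightharpoonup W$ as measures and $A\le\liminf\E|V|$.

Multiply \eqref{E: eq} by $(u-\delta)^+$, average, and let $\delta\to0$. This gives
\[
\tfrac12\E[m_s(u-\tilde u)^2]=b_s\,\E u^2 .
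\]
Since $u$ is bounded in $L^\infty$ and in $BV$, we have $\E[\theta^{-3-2s}(u-\tilde u)^2]\le C$. Multiplying the identity by $s$ and passing to the limit, we obtain $\E w^2\ge\frac12(1+\E w^2)$. Thus $w=\pm1$ almost everywhere.

\emph{Step 3: the inequalities.} By \eqref{E: parts}, if $g_s\to g$ in $W^{1,1}$, then $g_s*V\to g*W$ uniformly. In particular the right side of \eqref{E: s1} tends to $\E[W\cdot h*W]$. The left side is at least $(1-Cs)\,\E[(\mu_0+\mu_1c)\Theta]$ by \eqref{E: ks}, and
\[
\E\Theta=(\E|V|)^2-|\E V|^2,\qquad
\E[c\,\Theta]=\big|\E[|V|x]\big|^2-\big|\E[V\otimes x]\big|^2 .
\]
This proves (1).

For (2), let $e_s=\E V/|\E V|$, so that $e_s\to e$. Let $Y_s=h_s+(1-Cs)(Y-h)$. By \eqref{E: ks} we have $0\le Y_s-h_s\le k_s$, and hence
\[
Y_s*V_{e_s}\le k_s*V_{e_s}^++h_s*V_{e_s}\qquad\text{almost everywhere.}
\]
By Lemma \ref{L: point} the left side is nonpositive at some point. Since $Y_s\to Y$ in $W^{1,1}$, (2) follows.
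\end{proof}

In the next two sections we show that no such $w$ exists. Let $p_\ell$ be the mean square of the component of $w$ in the spherical harmonics of degree $\ell$. Then $p_0=0$ and $\sum p_\ell=1$. Integration by parts gives $\E W=3\E[wx]$ and $\E[W\otimes x]=\E[w(4x\otimes x-\mathrm{Id})]$. Hence
\begin{equation}\label{E: moments}
|\E W|^2=\tfrac94\,p_1,\qquad\big|\E[W\otimes x]\big|^2=\tfrac43\,p_2 .
\end{equation}

\section{An Upper Bound for the First Moment}\label{S: moment}

We apply part (2) of Proposition \ref{P: limit} with
\[
Y=\tfrac9{16}+g_1-g_2,\qquad
g_1=\frac\pi4\Big(\frac1S-\frac54\Big)\chi_{\{c\ge3/5\}},\qquad
g_2=\big(\tfrac9{16}-q\big)^+ .
\]
Both $g_1$ and $g_2$ are nonnegative and lie in $W^{1,1}$. Since $q$ is increasing and $q(0)=\pi/4$, the function $g_2$ is supported in $\{c<0\}$.

\begin{lemma}\label{L: Y}
We have $h\le Y\le q$.
\end{lemma}

\begin{proof}
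Let $c\ge3/5$, so that $t=\tan(\theta/2)\le1/2$. By \eqref{E: kernels} and the inequality $\arctan t\ge t-t^3/3$,
\[
\frac\pi S-4h=(1+t^2)^2\,\frac{\arctan t}t+(1+t^2)\Big(1-\frac\pi2t\Big)\ge2-\frac\pi2t+\frac83t^2-\frac\pi2t^3 .
\]
The cubic is decreasing, and it exceeds $1.68$ at $t=1/2$. Since $\frac{5\pi}{16}-0.42<\frac9{16}$, we get
\[
h\le\frac\pi{4S}-0.42\le Y\le\frac\pi{4S}\le q .
\]
For $c\le3/5$ we have $Y=\min\{\frac9{16},q\}$, while $h\le h(3/5)\le\frac9{16}$ and $h\le q$.
\end{proof}

\begin{lemma}\label{L: B}
For all $x,e\in\Sp$,
\[
|g_1*W_e(x)|+|g_2*W_e(x)|\le\frac4\pi\cdot0.23 .
\]
\end{lemma}

\begin{proof}
Changing the sign of $e$, we may write $e=\alpha x+\beta\nu$, where $\nu\perp x$ is a unit vector, $\alpha,\beta\ge0$ and $\alpha^2+\beta^2=1$. Write $y\cdot\nu=S\omega$. For fixed $c$, the variable $\omega$ is uniformly distributed on $[-1,1]$, and $c$ has density $\frac2\pi S$. For $g=g_1$ or $g_2$, formula \eqref{E: parts} with $s=0$ becomes
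\[
g*W_e(x)=-\E_y[w\,(\alpha P-\beta\omega Q)],
\]
where
\[
P=S^2g'-3cg=\frac{(S^3g)'}S,\qquad Q=S(cg'+3g).
\]
In both cases $cg'\ge0$, so $Q\ge0$. Integration by parts gives $\int QS\,dc=2\int g\,dc$. For $r\in\R$ and $\sigma>0$, the average of $|r-\sigma\omega|$ over $\omega$ is at most $\frac\sigma2+\min\{|r|,\frac{r^2}{2\sigma}\}$. Since $|w|=1$, it follows that
\begin{equation}\label{E: g}
\frac\pi4|g*W_e(x)|\le\frac\beta2\int g\,dc+\min\Big\{\frac\alpha2\int|P|S\,dc,\ \frac{\alpha^2}{4\beta}\int_{\{g>0\}}\frac{P^2}QS\,dc\Big\}.
\end{equation}

\emph{The kernel $g_1$.} We have
\[
\tfrac12\int g_1\,dc=\tfrac\pi8\big(\arcsin\tfrac45-\tfrac12\big)<0.1678 ,
\]
and, on the support of $g_1$,
\[
P=\frac\pi4\,\frac cS\Big(\frac{15S}4-2\Big),\qquad Q=\frac\pi4\Big(\frac1{S^2}+2-\frac{15S}4\Big).
\]
The function $P$ changes sign only at $S=8/15$. On each side of this point, $\int|P|S\,dc$ equals $\max S^3g_1=\frac{16\pi}{675}<0.0745$. For $S\le8/15$ we have $|P|/Q\le S(2-15S/4)\le4/15$. For $8/15\le S\le4/5$ we have $P/Q\le S^2g_1'/(Scg_1')\le4/3$. Therefore
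\[
\tfrac12\int|P|S\,dc<0.0745,\qquad\tfrac14\int\frac{P^2}QS\,dc<\tfrac14\big(\tfrac4{15}+\tfrac43\big)0.0745=0.0298 .
\]

\emph{The kernel $g_2$.} Put $\psi=\pi-\theta$. Then $\int_{-1}^cq=\frac12(1-\psi\cot\psi)$, which gives
\[
\int_{-1}^{-0.3}\big(\tfrac9{16}-q\big)dc<0.09284 .
\]
Also $q(-0.31)<\frac9{16}<q(-0.3)<\frac9{16}+0.002$. Hence $\frac12\int g_2\,dc<0.0465$.

On its support, $S^3g_2=\frac9{16}\sin^3\psi-\frac12(\psi-\sin\psi\cos\psi)$. The derivative of this function in $\psi$ is $\sin^2\psi\,(\frac{27}{16}\cos\psi-1)$. So it increases until $\cos\psi=16/27$ and then decreases to zero. Thus
\[
\tfrac12\int|P|S\,dc=\max S^3g_2<0.0644 .
\]

\emph{The sum.} By \eqref{E: g} it suffices to show that
\[
f:=0.2143\,\beta+0.0644\,\alpha+\min\{0.0745\,\alpha,\ 0.0298\,\alpha^2/\beta\}\le0.23 .
\]
If $\beta\le0.37$, then $f\le0.0793+0.1389<0.23$. In general $\alpha^2/\beta=1/\beta-\beta$, so
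\[
f\le0.1845\,\beta+0.0644\,\alpha+0.0298/\beta .
\]
If $\beta\ge0.87$, the Cauchy--Schwarz inequality gives $f\le0.1955+0.0343<0.23$. If $0.37\le\beta\le0.87$, we use $3\alpha+4\beta\le5$ to get $f\le0.1074+0.0987\,\beta+0.0298/\beta$. This function is convex and is less than $0.228$ at both endpoints.
\end{proof}

\begin{proposition}\label{P: upper}
We have $p_1<0.121$.
\end{proposition}

\begin{proof}
We may assume $\E W\ne0$. By Lemma \ref{L: Y}, Proposition \ref{P: limit}(2) applies to $Y$. At the point $x$ that it provides,
\[
\tfrac9{16}|\E W|\le g_2*W_e(x)-g_1*W_e(x)\le\tfrac4\pi\cdot0.23 .
\]
So $|\E W|<0.521$, and we conclude by \eqref{E: moments}.
\end{proof}

\section{Spherical Harmonics}\label{S: harmonics}

We now estimate both sides of Proposition \ref{P: limit}(1) in terms of the numbers $p_\ell$. The identities below are first obtained for smooth $w$. They extend to $w\in BV\cap L^\infty$ by mollification, since the convolutions involved then converge uniformly.

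\begin{lemma}\label{L: hardy}
We have $\E[W\cdot h*W]\le0.609+0.313\,p_1+0.083\,p_2$.
\end{lemma}

\begin{proof}
With $r=e^{-|t|}$, the kernel $(r^{-2}-1)\kappa_0$ is the Poisson kernel of the unit ball of $\R^4$. Hence convolution with $\kappa_0(t,\cdot)$ multiplies harmonics of degree $j$ by $e^{-(j+1)|t|}/(2\sinh|t|)$. Convolution with $h$ therefore multiplies them by
\[
\hat h_j=\int_0^\infty e^{-(j+1)t}\tanh\frac t2\,dt .
\]
We have $\hat h_j+\hat h_{j+1}=\frac1{(j+1)(j+2)}$. Since $\tanh z\ge z-z^3/3$, we also have $\hat h_j\ge\frac1{2(j+1)^2}-\frac1{4(j+1)^4}$.

Let $Z$ be a harmonic polynomial of degree $\ell$ with $\E Z^2=1$. Its spherical gradient $\nabla Z-\ell Zx$ has mean square $\ell(\ell+2)$ and has components of degrees $\ell-1$ and $\ell+1$ only. The component of degree $\ell-1$ is $\frac{\ell+2}{2\ell+2}\nabla Z$, with mean square $\frac{\ell(\ell+2)^2}{2\ell+2}$. The quadratic form is rotation invariant, so different values of $\ell$ do not interact. Thus $\E[W\cdot h*W]=\sum c_\ell p_\ell$, where
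\begin{align*}
c_\ell&=\frac{\ell(\ell+2)}{2\ell+2}\big((\ell+2)\hat h_{\ell-1}+\ell\,\hat h_{\ell+1}\big)
=1+\frac1{(\ell+1)^2}-\ell(\ell+2)\hat h_\ell\\
&\le\frac12+\frac7{4(\ell+1)^2}-\frac1{4(\ell+1)^4}.
\end{align*}
This gives $c_1\le0.922$, $c_2\le0.692$, and $c_\ell\le0.609$ for $\ell\ge3$.
\end{proof}

\begin{lemma}\label{L: iso}
We have
\[
A\ge\frac{8\pi}{\pi^2+4}\Big(1-\frac{3\pi}{16}\,p_1\Big)\qquad\text{and}\qquad A\ge\frac{2\pi}3\,p_2 .
\]
\end{lemma}

\begin{proof}
Let $g\in W^{1,1}$ have eigenvalues $\hat g_\ell$, and let $\xi=\nabla_{\Sp}(g*w)$. For a unit vector $\nu\perp x$ we have $\xi(x)\cdot\nu=\E_y[w\,g'(c)S\omega]$, with $\omega$ as in Lemma \ref{L: B}. Since $|w|=1$,
\begin{equation}\label{E: dual}
\sum_\ell\ell(\ell+2)\hat g_\ell\,p_\ell=\E[\xi\cdot W]\le A\max|\xi|\le\frac A\pi\int_0^\pi|g'(\cos\theta)|\sin^3\theta\,d\theta .
\end{equation}

Let $G$ be the Green function of $\Sp$, so that $\ell(\ell+2)\hat G_\ell=1$ for $\ell\ge1$. The flux of its gradient through a geodesic sphere is $\frac2\pi S^3G'$. This equals the normalized volume $(\pi-\theta+Sc)/\pi$ of the exterior of that sphere. So $G'=q$.

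Take $g=G-\frac\pi4c$. The left side of \eqref{E: dual} is $1-\frac{3\pi}{16}p_1$. The derivative $g'=q-\frac\pi4$ has the sign of $c$, so the integral on the right is
\[
\frac12\Big(\int_0^{\pi/2}-\int_{\pi/2}^\pi\Big)(\pi-\theta+\sin\theta\cos\theta)\,d\theta=\frac{\pi^2+4}8 .
\]
This proves the first inequality.

For the second, take $g=3(4c^2-1)$, the kernel of the projection onto degree two. Then \eqref{E: dual} reads $8p_2\le12A/\pi$.
\end{proof}

\begin{proposition}\label{P: lower}
We have $p_1>0.121$.
\end{proposition}

\begin{proof}
The kernel $k$ is convex, so it lies above its tangent line at $c=-1/2$. By \eqref{E: kernels}, $k'=\frac{\pi-\theta}{2S^3}+\frac{3c}{S^2}k$. The tangent line is therefore $\mu_0+\mu_1c$, with
\[
\mu_0=\frac{2\pi}{9\sqrt3}=0.40306\ldots,\qquad\mu_1=4\mu_0-\frac43=0.27893\ldots
\]
Proposition \ref{P: limit}(1), together with \eqref{E: moments} and Lemma \ref{L: hardy}, gives
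\[
0.403\,A^2\le0.609+1.22\,p_1+0.455\,p_2 .
\]
Suppose that $p_1\le0.121$. By Lemma \ref{L: iso} we have $A\ge1.68$ and $0.455\,p_2\le0.218\,A$. Hence
\[
0.403\,A^2-0.218\,A\le0.757 .
\]
For $A\ge1.68$ the left side is at least $0.771$. This is a contradiction.
\end{proof}

\section{Regularity of the Free Boundaries}\label{S: proof}

\begin{proof}[Proof of Theorem II]
A minimizing cone over $\R^N$ with $N<4$, extended trivially in the remaining variables, is a minimizing cone over $\R^4$ by Fubini's theorem. So we may take $N=4$. If the theorem failed, Proposition \ref{P: limit} would produce a function $w$ satisfying both Proposition \ref{P: upper} and Proposition \ref{P: lower}. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem I]
Let $x_0\in\Gamma^+$. By Theorem \ref{T: allen}, $U\ge0$ in a ball $B$ centered at $x_0$. Split functions on $B$ into their even and odd parts in $x_{N+1}$. The Dirichlet integral splits accordingly, and the trace depends only on the even part. So the even part of $U$, divided by $\sqrt{\lambda^+}$, is a nonnegative even minimizer with $\lambda^+=1$. Its free boundary is $\Gamma^+\cap B$. Theorem II gives $k_s^*\ge5$, and Theorem \ref{T: ekpss} applies. Near $\Gamma^-$ we argue with $-U$.
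\end{proof}

\appendix
\section{Proof of the Stability Inequalities}

\begin{proof}[Proof of Theorem \ref{T: stability}]
We approximate $u$ by smooth minimizers of a semilinear problem. Fix $R>0$, and let $H$ be the space of functions in $H^s(\R^4)$ that vanish outside $B_R\subset\R^4$.

\emph{Step 1: approximation.} We claim that $\varphi\in H$ and $I(\varphi)\le0$ imply $\varphi=0$. Indeed,
\[
0\le I(\varphi^+)+I(-\varphi^-)=I(\varphi)-2\iint K\varphi^+\tilde\varphi^- .
\]
So $I(\varphi)=0$ and $\varphi$ has one sign. Then $u+\varphi$ is also a minimizer in every larger ball. In the nonempty open set $\{u>0\}\setminus\overline{B_R}$, both $u$ and $u+\varphi$ are annihilated by $\cL$. At a point $x$ of this set we get $\int K(x-y)\varphi(y)\,dy=0$, which proves the claim.

Let $T$ be smooth and nondecreasing, with $T=0$ on $(-\infty,0]$ and $T=1$ on $[1,\infty)$. Let $\varphi_\eps\in H$ minimize the functional obtained from \eqref{E: I} by replacing $\chi_{\{u+\varphi>0\}}$ with $T((u+\varphi)/\eps)$, the last integral being taken over $B_R$. The minimum is nonpositive, so $\varphi_\eps$ is bounded in $H$. By Fatou's lemma, every weak limit $\varphi$ satisfies $I(\varphi)\le0$, and hence is zero. The same energy comparison then gives $\cE(\varphi_\eps,\varphi_\eps)\to0$.

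Put $u_\eps=u+\varphi_\eps$ and $f_\eps(t)=\frac\Lambda{2\eps}T'(t/\eps)$. In $B_R$ we have $\cL u_\eps+f_\eps(u_\eps)=0$, so $u_\eps$ is smooth there. The second variation gives
\begin{equation}\label{E: second}
\cE(F,F)+\int f_\eps'(u_\eps)F^2\ge0
\end{equation}
for Lipschitz $F$ with compact support in $B_R$.

\emph{Step 2: the inequalities for $u_\eps$.} Let $K_\rho(z)=K(z)\zeta(|z|/\rho)$, where $\zeta$ is a smooth cutoff with $\chi_{[0,1]}\le\zeta\le\chi_{[0,2]}$. Let $K^\rho=K-K_\rho$, and let $\cL_\rho$ and $\cE_\rho$ correspond to $K_\rho$. Put
\[
V_\eps=\nabla u_\eps,\qquad\Psi=f_\eps'(u_\eps)+\|K^\rho\|_{L^1},\qquad G_\eps=\int\nabla K^\rho(\cdot-y)\,u_\eps(y)\,dy .
\]
Differentiating the equation, we get $\cL_\rho V_\eps+\Psi V_\eps=G_\eps$ in $B_{R-3\rho}$. For $F\ge0$, \eqref{E: second} implies $\cE_\rho(F,F)+\int\Psi F^2\ge0$.

Let $\eta\ge0$ be smooth and supported in $B_{R-3\rho}$. Let $X$ denote either $V_\eps$ or $-(V_\eps)_e^-\,e$, with $|e|=1$. In both cases $X\cdot V_\eps=|X|^2$. Take $F=\eta|X|$, and eliminate $\Psi$ by testing the equation for $V_\eps$ with $\eta^2X$. Write the principal value as a limit of integrals over $\{|x-y|>r\}$ and symmetrize. We obtain
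\[
0\le\lim_{r\to0}\iint_{|x-y|>r}K_\rho\Big(\eta^2X\cdot\tilde V_\eps-\eta\tilde\eta\,|X||\tilde X|\Big)+\int\eta^2X\cdot G_\eps .
\]
Let $E_\eps=\int\eta^2|V_\eps||G_\eps|$. The two choices of $X$ give
\begin{align}
\iint K_\rho\,\eta\tilde\eta\,\Theta_\eps&\le\frac12\iint K_\rho(\eta-\tilde\eta)^2\,V_\eps\cdot\tilde V_\eps+E_\eps,\label{E: e1}\\
\iint K_\rho\,\eta^2(V_\eps)_e^-(\tilde V_\eps)_e^+&\le\frac12\iint K_\rho(\eta-\tilde\eta)^2(V_\eps)_e^-(\tilde V_\eps)_e^-+E_\eps .\label{E: e2}
\end{align}

\emph{Step 3: convergence of the gradients.} For $\delta\le\rho$ we have
\[
\big|\nabla_x\nabla_y\big[K_\delta(\eta-\tilde\eta)^2\big]\big|\le CK,
\]
with $C$ independent of $\delta$. Also $\nabla_x\cdot\nabla_y(u_\eps-\tilde u_\eps)^2=-2V_\eps\cdot\tilde V_\eps$. Two integrations by parts give
\begin{equation}\label{E: near}
\Big|\iint K_\delta(\eta-\tilde\eta)^2\,V_\eps\cdot\tilde V_\eps\Big|\le C\iint_{\{x,y\in B_R,\ |x-y|\le2\delta\}}K(u_\eps-\tilde u_\eps)^2 .
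\end{equation}
By Step 1 the right side is bounded, and its upper limit as $\eps\to0$ tends to zero with $\delta$.

Suppose that the support of $\eta$ has diameter less than $\rho$. Then $K_\rho$ is bounded below on the support of $\eta\tilde\eta$, and \eqref{E: e1} and \eqref{E: near} give
\[
\Big(\int\eta|V_\eps|\Big)^2-\Big|\int\eta V_\eps\Big|^2\le C+C\int\eta|V_\eps| .
\]
The term $\int\eta V_\eps=-\int u_\eps\nabla\eta$ is bounded. Since $\rho$ is arbitrary, $V_\eps$ is bounded in $L^1_{loc}(B_R)$. By \eqref{E: e1} again, $\iint K\Theta_\eps$ is bounded on compact subsets of $B_R\times B_R$.

In particular $u\in BV_{loc}$. The functions $(u-t)^+$ are locally Lipschitz, with gradient $\chi_{\{u>t\}}\nabla u$. Letting $t\to0$, we see that $u\in W^{1,1}_{loc}$.

Along a subsequence, $|V_\eps|\rightharpoonup|V|+\mu$ for some measure $\mu\ge0$. The weak limit of $\Theta_\eps$ is at least $\mu\otimes\mu$. Hence $\iint K\,d\mu\,d\mu$ is locally finite. On the other hand, cutting a cube $Q\Subset B_R$ into cubes of side $r$ and using the Cauchy--Schwarz inequality, we find
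\[
\iint_{Q\times Q}K\,d\mu\,d\mu\ge c\,r^{-2s}\mu(Q)^2\qquad\text{for all small }r .
\]
So $\mu=0$. By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, we also have $(V_\eps)_e^\pm\rightharpoonup V_e^\pm$.

\emph{Step 4: passing to the limit.} By Step 3 the left sides of \eqref{E: e1} and \eqref{E: e2} are lower semicontinuous. On the right sides, the parts with the continuous kernel $K_\rho-K_\delta$ converge. The remaining parts are at most
\[
\iint K_\delta(\eta-\tilde\eta)^2|V_\eps||\tilde V_\eps|\le C\delta^2+\Big|\iint K_\delta(\eta-\tilde\eta)^2\,V_\eps\cdot\tilde V_\eps\Big|,
\]
where we used the local bound on $\iint K\Theta_\eps$. By \eqref{E: near} this is small when $\delta$ is small.

Hence \eqref{E: e1} and \eqref{E: e2} hold for $V$, and $\iint K_\rho(\eta-\tilde\eta)^2|V||\tilde V|$ is finite. The error term becomes $\int\eta^2|V||G|$, where $G=\int\nabla K^\rho(\cdot-y)u(y)\,dy$. The radius $R$ no longer appears, so these inequalities hold for every $\eta$ and every $\rho$.

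Finally, let $\rho\to\infty$. On the support of $\eta$ we have $|G|\le C\rho^{-1-s}$ for large $\rho$. By homogeneity, $\int_{|y|>1}|y|^{-4-2s}|V|\,dy$ is finite. Monotone convergence on the left and dominated convergence on the right give \eqref{E: S1} and \eqref{E: S2}.
\end{proof}

\end{document}
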